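\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\sech}{sech}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[An inverse problem with data on disjoint sets]{Uniqueness and non-uniqueness for an inverse problem in electromagnetism with data on disjoint sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The electric field is prescribed on one open subset of the boundary of a ball and the magnetic field is measured on another, which may be disjoint from the first. We prove that these data, at one frequency, determine the permittivity, conductivity and permeability if and only if the closed convex hulls of the two sets meet. The coefficients are smooth and are assumed to coincide only near the two sets. If the hulls are disjoint, uniqueness fails even when all frequencies are used. The same criterion is proved for the Schr\"odinger equation in every dimension $n\ge2$.
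\end{abstract}

\section{Introduction}

Let $\Omega$ be the unit ball of $\R^3$, with outward unit normal $N$. Suppose that it is filled with an isotropic medium of permittivity $\varepsilon$, conductivity $\sigma$ and permeability $\mu$. At a frequency $\omega>0$ the electric and magnetic fields obey
\begin{equation}\label{maxwell}
\nabla\times H+i\omega\gamma E=0,\qquad \nabla\times E-i\omega\mu H=0\qquad\text{in }\Omega,
\end{equation}
where $\gamma=\varepsilon+i\sigma/\omega$. The frequency is \emph{resonant} if \eqref{maxwell} has a non-zero solution with $N\times E=0$ on $\partial\Omega$. There are no resonant frequencies when $\sigma\ge0$ and $\sigma\not\equiv0$.

We study the recovery of $\mu$ and $\gamma$ when the sources and the receivers occupy different parts of $\partial\Omega$.

\begin{definition}\label{def:sets}
Let $\Gamma_D$, $\Gamma_N$ be non-empty open subsets of $\partial\Omega$. They are \emph{linked} if the convex hulls of $\overline{\Gamma_D}$ and $\overline{\Gamma_N}$ have a common point. Equivalently, no plane strictly separates $\overline{\Gamma_D}$ from $\overline{\Gamma_N}$.
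\end{definition}

\begin{definition}
The pair $\mu,\gamma$ is \emph{admissible} if $\varepsilon,\sigma,\mu\in C^\infty(\overline\Omega)$, with $\varepsilon,\mu>0$ and $\sigma\ge0$ on $\overline\Omega$.
\end{definition}

\begin{definition}
Let $\mu,\gamma$ be admissible and $\omega$ non-resonant. For a smooth tangential field $f$ with compact support in $\Gamma_D$, let $(E,H)$ solve \eqref{maxwell} with $N\times E=f$ on $\partial\Omega$. The boundary data are the map
\[
\Lambda(\mu,\gamma;\Gamma_D,\Gamma_N):f\longmapsto N\times H|_{\Gamma_N}.
\]
\end{definition}

Our main result decides, for every choice of the two sets, whether these data suffice.

\begin{theorem}\label{main}
Let $\Gamma_D$, $\Gamma_N$ be as in Definition \ref{def:sets}.

i) Suppose that they are linked. Let $\mu_j,\gamma_j$, $j=1,2$, be admissible pairs which coincide in a neighbourhood of $\overline{\Gamma_D}\cup\overline{\Gamma_N}$ in $\overline\Omega$. If
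\begin{equation}\label{data}
\Lambda(\mu_1,\gamma_1;\Gamma_D,\Gamma_N)=\Lambda(\mu_2,\gamma_2;\Gamma_D,\Gamma_N)
\end{equation}
at one frequency which is non-resonant for both, then $\mu_1=\mu_2$ and $\gamma_1=\gamma_2$ in $\Omega$.

ii) Suppose that they are not linked. Then there are two different admissible media which coincide in a neighbourhood of $\overline{\Gamma_D}\cup\overline{\Gamma_N}$ and satisfy \eqref{data} at every non-resonant frequency. They can be chosen lossless with $\mu_1=\mu_2$, or lossy and hence without resonant frequencies.
\end{theorem}

The size of the sets therefore plays no role. Sources on two tiny discs at the poles and receivers on two tiny antipodal discs on the equator determine the medium. Sources on almost all of the northern hemisphere and receivers on almost all of the southern one do not, however thin the equatorial band between them.

The method also applies to the scalar problem. Let $\Omega$ be the unit ball of $\R^n$, and let $q\in C^\infty(\overline\Omega)$ be such that $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. For $f\in C_0^\infty(\Gamma_D)$ put $\Lambda_qf=\partial_Nu|_{\Gamma_N}$, where $(-\Delta+q)u=0$ and $u|_{\partial\Omega}=f$. Linked sets are defined as before.

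\begin{theorem}\label{scalar}
Let $n\ge2$. If $\Gamma_D$, $\Gamma_N$ are linked, $q_1=q_2$ near $\overline{\Gamma_D}\cup\overline{\Gamma_N}$ and $\Lambda_{q_1}=\Lambda_{q_2}$, then $q_1=q_2$. If they are not linked, there is a one-parameter family of distinct, arbitrarily small, non-negative potentials which vanish near $\overline{\Gamma_D}\cup\overline{\Gamma_N}$ and have the same map $\Lambda_q$.
\end{theorem}

The scalar problem originates with Calder\'on \cite{C}, and was solved for full data and $n\ge3$ by Sylvester and Uhlmann \cite{SU}. Partial data have been treated by Carleman estimates \cite{KSU,KS13}, by reflection \cite{I}, and by Runge approximation for coefficients known near the whole boundary \cite{AU}. A recent preprint of OpenAI \cite{OAI} proves uniqueness for smooth conductivities, also anisotropic ones, when $\Gamma_D=\Gamma_N$ is arbitrary.

Data on disjoint sets appear among the open questions in the survey of Kenig and Salo \cite{KS14}. In the plane, Imanuvilov, Uhlmann and Yamamoto \cite{IUY} proved uniqueness when each set consists of two arcs and the four arcs alternate. This is the closest earlier positive result. It is a linked configuration, and it needs no knowledge of the potential near the arcs. Daud\'e, Kamran and Nicoleau \cite{DKN1,DKN2} constructed counterexamples on Riemannian manifolds, using separation of variables on cylinders, isospectral potentials and conformal changes. For the wave equation, Lassas and Oksanen \cite{LO} proved uniqueness from disjoint sets under a spectral condition.

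For Maxwell's equations, uniqueness from full data is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}; see also \cite{OS,CZ}. Data on a common set $\Gamma_D=\Gamma_N$ were considered by Caro, Ola and Salo \cite{COS} and by Caro \cite{Ca} when the rest of the boundary is flat or spherical. Brown, Marletta and Reyes \cite{BMR} allowed a general domain, with coefficients which coincide near all of $\partial\Omega$. Carleman estimates were applied in \cite{ChOST}.

To our knowledge, Theorems \ref{main} and \ref{scalar} are the first fixed-frequency uniqueness results in dimension three for small disjoint sets in which the coefficients are unknown near the rest of the boundary. We also know of no earlier necessary and sufficient condition on the two sets. Part ii) shows that the hypothesis of \cite{BMR} cannot simply be dropped when the sets are disjoint. Our proof uses the conformal symmetries of the ball, and we do not treat other domains.

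The argument is as follows. A point $a$ near the receivers and a point $c$ near the sources define the function $s=\log(|x-a|/|x-c|)$, which turns the ball into a cylinder. For any $y$, we show that the field of a dipole at $y$ in the first medium, as seen near $a$, continues to a solution for the second medium in $\{s<s(y)\}$. For linked sets these regions cover everything except $y$, and the continuations agree. Their singularity at $y$ is weaker than that of a quadrupole. This forces the fields of the two media to be related by a matrix function, which can only be the identity.

Several ideas are borrowed. A kernel which solves one equation in $x$ and the other in $y$ is central in \cite{OAI}, although no result of that paper is used here. The continuation of such kernels by doubly orthogonal expansions goes back to work on separately harmonic functions \cite{Z}. Logarithmic weights come from \cite{KSU,KS13}, the first order form of the equations from \cite{OS}, and the convexity argument of Lemma \ref{three} from Agmon and Nirenberg \cite{AN}. The counterexample uses separation of variables on a cylinder, as in \cite{DKN1,DKN2}, together with the classical reciprocity of one-dimensional transmission.

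Section 2 introduces the equations and the cylinder. Section 3 turns the boundary data into an interior identity. Section 4 contains a density lemma and a quantitative unique continuation estimate, and Section 5 constructs the special solutions. The two parts of Theorem \ref{main} are proved in Sections 6 and 7, and Theorem \ref{scalar} in Section 8.

\medskip
\noindent\emph{Notation.} The dot product and the pairing $\langle\psi,\psi'\rangle=\int_\Omega\psi\cdot\psi'\,dx$ are bilinear. The transpose of a matrix $G$ is $G^t$. Functions given on a subset of $\Omega$ are extended by zero when used as sources. For a self-adjoint operator $A$ we write $\langle A\rangle=(1+A^2)^{1/2}$.

\section{The equations}

For $\psi=(E,H)$ put
\[
\cL\psi=(\nabla\times H+i\omega\gamma E,\ \nabla\times E-i\omega\mu H).
\]
A direct computation gives
\begin{equation}\label{green}
\cL\psi\cdot\psi'-\psi\cdot\cL\psi'=\nabla\cdot(H\times E'+E\times H').
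\end{equation}
At a non-resonant frequency, $\cL:H_0(\mathrm{curl})\times H(\mathrm{curl})\to L^2(\Omega;\C^6)$ has a bounded inverse $R$; see \cite{Mo}. By \eqref{green}, $\langle RF,F'\rangle=\langle F,RF'\rangle$. The operators of the medium $\mu_j,\gamma_j$ are denoted by $\cL_j$, $R_j$.

Let $O$ be relatively open in $\overline\Omega$. A \emph{$j$-solution in $O$} is a field $\psi$, locally in $H(\mathrm{curl})$ up to the boundary, with $\cL_j\psi=0$ in $O\cap\Omega$ and $N\times E=0$ on $O\cap\partial\Omega$. It satisfies $\nabla\cdot(\gamma_jE)=\nabla\cdot(\mu_jH)=0$, and $N\cdot H=0$ on $O\cap\partial\Omega$. We use two standard facts.

\smallskip
\emph{Regularity} \cite{We}. A $j$-solution is smooth in $O$, and its $C^k$ norms on compact subsets are controlled by its $L^2$ norm. In particular, $L^2$ limits of $j$-solutions are $j$-solutions. For balls $B(x,r)\subset O\cap\Omega$,
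\begin{equation}\label{interior}
|\psi(x)|\le Cr^{-3/2}\norm{\psi}_{L^2(B(x,r))}.
\end{equation}

\emph{Unique continuation.} Since $|\Delta\psi|\le C(|\nabla\psi|+|\psi|)$, a $j$-solution in a connected set vanishes if it vanishes in an open subset \cite{Ar}. By extension by zero, the same holds if the tangential components of both $E$ and $H$ vanish on an open piece of a smooth surface.

\smallskip
For $y\in\Omega$ and $p\in\C^6$, the dipole field $G_j(\cdot,y)p$ is the $j$-solution in $\overline\Omega\setminus\{y\}$ defined by
\begin{equation}\label{dipole}
\langle G_j(\cdot,y)p,F\rangle=p\cdot(R_jF)(y)
\end{equation}
for all $F\in L^2$ which vanish near $y$.

Now let $a\ne c$ be points of $\partial\Omega$, and put
\[
s(x)=s_{a,c}(x)=\log\frac{|x-a|}{|x-c|},\qquad \varrho(x)=\frac{|x-a|\,|x-c|}{|a-c|}.
\]
Inversion about $c$ maps $\Omega$ onto a half-space. Polar coordinates about the image of $a$ then identify $\overline\Omega\setminus\{a,c\}$ with the cylinder $\R\times S$, where $S$ is a closed unit hemisphere and $s$ is the coordinate on $\R$. The Euclidean metric becomes $\varrho^2(ds^2+g_S)$. With $s(a)=-\infty$ and $s(c)=+\infty$, write
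\[
\Omega^-_t=\{x\in\overline\Omega:s(x)<t\},\qquad \Omega^+_t=\{x\in\overline\Omega:s(x)>t\}.
\]
These sets are bounded by spheres or planes orthogonal to $\partial\Omega$. Their intersections with $\Omega$ are thus half-spaces of the hyperbolic metric of the ball. In particular, the intersection of any two such half-spaces is convex for that metric, hence connected.

Regard $E$ and $H$ as 1-forms, and let $*$ and $d^*$ refer to the product metric. Then \eqref{maxwell} reads
\begin{equation}\label{cyl}
*dH+i\omega\gamma\varrho E=0,\qquad *dE-i\omega\mu\varrho H=0,
\end{equation}
and it implies $d^*(\gamma\varrho E)=d^*(\mu\varrho H)=0$. On any bounded part of the cylinder, therefore,
\[
|(d+d^*)E|+|(d+d^*)H|\le C|\psi|.
\]

On forms of all degrees, $d+d^*=\mathcal J\partial_s+D_S$. Here $\mathcal J=ds\wedge{}-\iota_{\partial_s}$ is unitary and skew-adjoint, and $D_S$ acts on $\alpha+ds\wedge\beta$ as $d_S+d_S^*$ on $\alpha$ and as $-(d_S+d_S^*)$ on $\beta$. The operator $D_S$ is self-adjoint under either the relative or the absolute boundary condition on $\partial S$ \cite[Chapter 5]{T}, and it anticommutes with $\mathcal J$. So $\mathcal J^{-1}D_S$ is self-adjoint. For a $j$-solution, $E$ satisfies the relative condition and $H$ the absolute one.

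Let $A$ be the direct sum of these two realizations of $\mathcal J^{-1}D_S$. Write $\psi(t)$ for the values of $\psi$ on the slice $\{s=t\}$, and $\norm{\psi(t)}$ for their $L^2(S)$ norm. We have shown that, on every bounded interval of $t$, all $j$-solutions satisfy
\begin{equation}\label{evol}
\norm{\partial_t\psi(t)+A\psi(t)}\le M\norm{\psi(t)}
\end{equation}
with a constant $M$ independent of $\psi$.

\section{An orthogonality identity}

Until the end of Section 6 we assume the hypotheses of Theorem \ref{main} i). Let $W$ be a relatively open subset of $\overline\Omega$ which contains $\overline{\Gamma_D}\cup\overline{\Gamma_N}$ and on which the media coincide. Let $W_D$ be the union of the components of $W$ that meet $\Gamma_D$, and define $W_N$ likewise. Then $\overline{\Gamma_D}\subset W_D$ and $\overline{\Gamma_N}\subset W_N$.

\begin{proposition}\label{orth}
If $F,F'\in L^2(\Omega;\C^6)$ vanish outside $W_D$ and $W_N$ respectively, then
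\[
\langle(R_1-R_2)F,F'\rangle=\langle F,(R_1-R_2)F'\rangle=0.
\]
\end{proposition}

\noindent\textbf{Proof of Proposition \ref{orth}.}
Let $\psi_j^f$ be the solution in the $j$-th medium with $N\times E=f$, where $f$ is supported in $\Gamma_D$. The difference $\psi_1^f-\psi_2^f$ is a 1-solution in $W$. By \eqref{data} its tangential components vanish on $\Gamma_N$, so it vanishes in $W_N$.

Let $H_j$ be the magnetic part of $R_jF'$. Formula \eqref{green} gives
\[
\langle F',\psi_j^f\rangle=-\int_{\partial\Omega}H_j\cdot f.
\]
The left side does not depend on $j$, so $N\times(H_1-H_2)=0$ on $\Gamma_D$. Since $(R_1-R_2)F'$ is a 1-solution in $W$, it vanishes in $W_D$. The symmetry of $R_j$ gives the other equality. \hfill$\square$

\section{Density and unique continuation results}

The first lemma says that remote sources produce all the first order jets that the equations allow. Its proof is the duality argument of Malgrange \cite{Ma}, used for scalar equations in \cite{LLS,OAI}.

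\begin{lemma}\label{jets}
Let $U$ be an open ball with $\overline U\subset\Omega$, and let $y\in\Omega\setminus\overline U$. The first order jets at $y$ of the fields $R_jF$, $F\in C_0^\infty(U;\C^6)$, are exactly the jets of fields $\psi$ with
\begin{equation}\label{jeteq}
\cL_j\psi(y)=0,\qquad \nabla\cdot(\gamma_jE)(y)=\nabla\cdot(\mu_jH)(y)=0.
\end{equation}
Thus $E(y)$, $H(y)$ and the symmetric trace-free parts of $\nabla E(y)$, $\nabla H(y)$ can be prescribed at will.
\end{lemma}

The second lemma is a three-slice inequality with no loss in the exponent.

\begin{lemma}\label{three}
Fix $a,c$ and $L>0$. Let $\psi$ be a $j$-solution near $\{s_1\le s\le s_2\}$, where $[s_1,s_2]\subset[-L-1,L+1]$. For $\tau\in\R$ put $B=\max_{i=1,2}e^{-\tau s_i}\norm{\psi(s_i)}$. Then
\begin{align}
\norm{\psi(t)}&\le Ce^{\tau t}B&&(s_1\le t\le s_2),\label{three1}\\
\norm{\langle A+\tau\rangle^{1/2}\psi(t)}&\le Ce^{\tau t}B&&(s_1+1\le t\le s_2-1),\label{three2}
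\end{align}
with $C$ independent of $\psi$, $\tau$, $s_1$, $s_2$ and $t$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{jets}.}
A linear functional on first order jets is a distribution $T$ of order at most one supported at $y$. Suppose that it annihilates the given fields. Define a distribution $w$ in $\Omega$ by $\langle w,F\rangle=\langle T,R_jF\rangle$. Then $\cL_jw=T$ and $w=0$ in $U$. By interior ellipticity and unique continuation, $w$ is supported at $y$.

Let $k$ be the order of $w$, and let the homogeneous polynomials $P_E(\xi)$, $P_H(\xi)$ represent its terms of order $k$. If $k\ge1$, the terms of order $k+1$ in $T$ vanish, so $\xi\times P_E=\xi\times P_H=0$. If $k\ge2$, the terms of order $k+1$ in the divergences of the two components of $T$ vanish too, so $\xi\cdot P_E=\xi\cdot P_H=0$. This gives $P_E=P_H=0$, a contradiction. Hence
\[
w=w_0\delta_y+(\alpha\nabla\delta_y,\beta\nabla\delta_y)
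\]
with constants $w_0,\alpha,\beta$. So $\langle T,\psi\rangle=\langle w,\cL_j\psi\rangle$ is a combination of the expressions in \eqref{jeteq}. The lemma follows by finite-dimensional duality. \hfill$\square$

\medskip
\noindent\textbf{Proof of Lemma \ref{three}.}
By unique continuation we may assume that $\psi(t)$ is never zero. Let $(\cdot,\cdot)$ be the Hermitian product on a slice, and put
\[
g=\partial_t\psi+A\psi,\qquad \nu=\frac{(A\psi,\psi)}{\norm{\psi}^2},\qquad z=A\psi-\nu\psi.
\]
Since $z\perp\psi$, \eqref{evol} gives
\[
\nu'=\frac{2\operatorname{Re}(z,\partial_t\psi)}{\norm{\psi}^2}=\frac{2\operatorname{Re}(z,g-z)}{\norm{\psi}^2}\le\frac{M^2}2,
\qquad \big|(\log\norm{\psi})'+\nu\big|\le M.
\]
Thus $\log\norm{\psi(t)}$ differs from a convex function by an amount bounded in terms of $M$ and $L$. The same is true of $\log\norm{\psi(t)}-\tau t$, and \eqref{three1} follows.

For \eqref{three2}, let $w(s)=\chi(s-t)e^{-\tau s}\psi(s)$, where $\chi\in C_0^\infty(-1,1)$ is fixed and $\chi(0)=1$. Since $A$ is self-adjoint, \eqref{evol} and \eqref{three1} give
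\[
\int\big(\norm{w'}^2+\norm{(A+\tau)w}^2\big)\,ds=\int\norm{w'+(A+\tau)w}^2\,ds\le CB^2.
\]
Also $\int\norm w^2ds\le CB^2$. Therefore
\[
\norm{\langle A+\tau\rangle^{1/2}w(t)}^2\le2\int\norm{w'}\,\norm{\langle A+\tau\rangle w}\,ds\le CB^2.
\]
\hfill$\square$

\section{The special solutions}\label{special}

\begin{proposition}\label{kernel}
Let $a\in W_N\cap\partial\Omega$ and $c\in W_D\cap\partial\Omega$ be distinct, and let $s=s_{a,c}$. There is a $6\times6$ matrix $K_{a,c}(x,y)$, defined for $x,y\in\Omega$ with $s(x)<s(y)$, with the following properties.

i) The columns of $K_{a,c}(\cdot,y)$ are 2-solutions in $\Omega^-_{s(y)}$, and $K_{a,c}(\cdot,y)=G_1(\cdot,y)$ near $a$.

ii) The columns of $K_{a,c}(x,\cdot)^t$ are 1-solutions in $\Omega^+_{s(x)}$, and $K_{a,c}(x,\cdot)^t=G_2(\cdot,x)$ near $c$.

iii) For each $y\in\Omega$ and $\kappa>0$ there is $C$ such that
\[
|K_{a,c}(x,y)|\le C|x-y|^{-15/4}
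\]
for all $x$ near $y$ with $s(y)-s(x)\ge\kappa|x-y|>0$.
\end{proposition}

A dipole field grows like $|x-y|^{-3}$ and a quadrupole field like $|x-y|^{-4}$. All that matters in iii) is that the exponent is less than $4$.

\medskip
\noindent\textbf{Proof of Proposition \ref{kernel}.}
Take $L\ge4$ so large that $\Omega^-_{-L}\subset W_N$ and $\Omega^+_L\subset W_D$. By Proposition \ref{orth}, the operator
\[
\cA:L^2(\Omega^+_L)\to L^2(\Omega^-_{-L}),\qquad \cA F=(R_jF)|_{\Omega^-_{-L}},
\]
is the same for $j=1,2$. It is compact by regularity. Take its singular value decomposition $\cA F_k=\lambda_kJ_k$, where $\lambda_k>0$, the $F_k$ are an orthonormal basis of $(\ker\cA)^\perp$, and the $J_k$ are an orthonormal basis of the closure of the range. Define
\[
v_k=R_2F_k,\qquad u_k=R_1\overline{J_k}.
\]
Then $v_k$ is a 2-solution in $\Omega^-_L$ and $u_k$ is a 1-solution in $\Omega^+_{-L}$. By the symmetry of $R_1$,
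\begin{equation}\label{ends}
v_k=\lambda_kJ_k\ \text{ in }\Omega^-_{-L},\qquad u_k=\lambda_k\overline{F_k}\ \text{ in }\Omega^+_L.
\end{equation}
Divide the indices into finite sets $I_\tau$, $\tau=1,2,\dots$, such that
\[
C^{-1}e^{-2\tau L}\le\lambda_k\le Ce^{-2\tau L}\qquad(k\in I_\tau).
\]
Here and below, constants may depend on $L$ but not on $\tau$. The kernel will be
\begin{equation}\label{series}
K(x,y)=\sum_{\tau=1}^\infty K_\tau(x,y),\qquad K_\tau(x,y)=\sum_{k\in I_\tau}\lambda_k^{-1}v_k(x)u_k(y)^t.
\end{equation}

\emph{Step 1: estimates for one block.} Let $v=\sum_{k\in I_\tau}\alpha_kv_k$ with $\sum|\alpha_k|^2=1$. The boundedness of $R_2$ and \eqref{ends} give
\begin{equation}\label{volume}
\norm v_{L^2(\Omega)}\le C,\qquad \norm v_{L^2(\Omega^-_{-L})}\le Ce^{-2\tau L}.
\end{equation}
By averaging in $s$, there are $s_1\in(-L-\tau^{-1},-L)$ and $s_2\in(L-\tau^{-1},L)$ with
\[
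\norm{v(s_1)}\le C\tau^{1/2}e^{-2\tau L},\qquad\norm{v(s_2)}\le C\tau^{1/2}.
\]
Lemma \ref{three} applies with $B\le C\tau^{1/2}e^{-\tau L}$ and yields
\begin{align}
\norm{v(t)}&\le C\tau^{1/2}e^{\tau(t-L)}&&(-L\le t\le L-1),\label{v1}\\
\norm{\langle A+\tau\rangle^{1/2}v(t)}&\le C\tau^{1/2}e^{\tau(t-L)}&&(|t|\le L-2).\label{v2}
\end{align}
In the same way, with $-\tau$ in place of $\tau$, the field $u=\sum_{k\in I_\tau}\alpha_ku_k$ satisfies
\[
\norm{u(t)}\le C\tau^{1/2}e^{-\tau(t+L)}\qquad(1-L\le t\le L).
\]

Fix $y\in\Omega$ with $|s(y)|\le L-3$. For small $r$, \eqref{interior} implies
\begin{equation}\label{point}
|u(y)|\le Cr^{-1}\sup_{|t-s(y)|\le Cr}\norm{u(t)}.
\end{equation}
Take $r$ to be a small multiple of $\tau^{-1}$, and then the supremum over $(\alpha_k)$. For a unit vector $p\in\C^6$ this gives
\begin{equation}\label{coeff}
\Big(\sum_{k\in I_\tau}\lambda_k^{-2}|p\cdot u_k(y)|^2\Big)^{1/2}\le C\tau^{3/2}e^{\tau(L-s(y))}.
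\end{equation}

\emph{Step 2: convergence.} Write $k_\tau=K_\tau(\cdot,y)p$. By \eqref{volume}, \eqref{v1} and \eqref{coeff},
\[
\norm{k_\tau}_{L^2(\Omega^-_t)}\le C\tau^2e^{-\tau(s(y)-t)}\qquad(-L\le t<s(y)).
\]
So $\sum k_\tau$ converges locally uniformly to a 2-solution in $\Omega^-_{s(y)}$.

By \eqref{dipole}, $p\cdot u_k(y)$ is the coefficient of $G_1(\cdot,y)p$ along $J_k$ in $L^2(\Omega^-_{-L})$. Hence, by \eqref{ends}, the restriction of $\sum k_\tau$ to $\Omega^-_{-L}$ is the orthogonal projection of $G_1(\cdot,y)p$ onto the closure of the range of $\cA$. If $J$ is orthogonal to that range, then $R_1\overline J=0$ in $\Omega^+_L$. By unique continuation $R_1\overline J=0$ in $\Omega^+_{-L}$, and so
\[
\langle G_1(\cdot,y)p,\overline J\rangle=p\cdot(R_1\overline J)(y)=0.
\]
The projection therefore leaves $G_1(\cdot,y)p$ unchanged. This proves i) for $|s(y)|\le L-3$.

Transposition exchanges the roles of $x$ and $y$, of the two media, and of the two ends in \eqref{ends} and \eqref{series}. So the same argument shows that the same series has property ii) for $|s(x)|\le L-3$. By unique continuation, each of i) and ii) determines $K$. The sums obtained from different values of $L$ thus agree. Since $L$ is arbitrarily large, they define $K_{a,c}$ for all $x,y\in\Omega$ with $s(x)<s(y)$.

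\emph{Step 3: the singularity.} Let $t=s(y)-\delta$ with $0<\delta<1$. By \eqref{v2} and \eqref{coeff},
\[
\norm{\langle A+\tau\rangle^{1/2}k_\tau(t)}\le C\tau^2e^{-\delta\tau}.
\]
H\"older's inequality with exponents $3$ and $3/2$ shows that
\[
\sum_{\tau\ge1}\tau^{-1/2}\big(1+(\lambda+\tau)^2\big)^{-1/2}\le C
\]
uniformly in $\lambda\in\R$. By the spectral theorem, every $h$ in the $L^2$ space of the slice satisfies
\[
\sum_{\tau}\tau^{-1/2}\norm{\langle A+\tau\rangle^{-1/2}h}^2\le C\norm h^2.
\]
The Cauchy--Schwarz inequality now gives
\[
\sum_\tau|(k_\tau(t),h)|\le C\Big(\sum_\tau\tau^{9/2}e^{-2\delta\tau}\Big)^{1/2}\norm h\le C\delta^{-11/4}\norm h.
\]
Thus the norm of $K_{a,c}(\cdot,y)p$ on the slice $\{s=s(y)-\delta\}$ is at most $C\delta^{-11/4}$. Apply the analogue of \eqref{point} at $x$, with $r$ a small multiple of $s(y)-s(x)$. It gives
\[
|K_{a,c}(x,y)|\le C(s(y)-s(x))^{-15/4}
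\]
for $x$ near $y$, which implies iii). \hfill$\square$

\section{Proof of uniqueness}

The linking hypothesis is used only in the following lemma. A \emph{pair} means two distinct points $a\in W_N\cap\partial\Omega$ and $c\in W_D\cap\partial\Omega$.

\begin{lemma}\label{geometry}
Let $y\in\Omega$.

i) For every $x\in\overline\Omega\setminus\{y\}$ there is a pair with $s_{a,c}(x)<s_{a,c}(y)$.

ii) There are $\kappa>0$ and finitely many pairs such that, for every $x$ near $y$, one of them satisfies $s_{a,c}(y)-s_{a,c}(x)\ge\kappa|x-y|$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{geometry}.}
Let $\phi=\ell_1/\ell_2$, where $\ell_1,\ell_2$ are real affine functions, $\ell_2>0$ on $\overline\Omega$, and $\phi$ is not constant. We claim that some pair satisfies $\phi(a)<\phi(c)$.

Let $z_0$ belong to both convex hulls. The affine function $\ell=\ell_1-\phi(z_0)\ell_2$ vanishes at $z_0$ and is not constant. There are therefore $a\in\overline{\Gamma_N}$ and $c\in\overline{\Gamma_D}$ with $\ell(a)\le0\le\ell(c)$. If one inequality is strict, the claim follows. Otherwise, note that the local extrema of $\ell$ on the sphere are global, so it cannot have both a local minimum at $a$ and a local maximum at $c$. A small displacement of one of the two points makes one inequality strict. This proves the claim.

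For $z\in\partial\Omega$ we have $|x-z|^2=1+|x|^2-2x\cdot z$, which is affine in $z$. For i), apply the claim to
\begin{equation}\label{phi}
\phi(z)=\frac{|x-z|^2}{|y-z|^2}\qquad(z\in\partial\Omega).
\end{equation}
This function is constant only if $x=y$ or $x=y/|y|^2$, and the latter point is outside $\overline\Omega$. The inequality $\phi(a)<\phi(c)$ is equivalent to $s_{a,c}(x)<s_{a,c}(y)$.

For ii), let $e$ be a unit vector and apply the claim to $\phi(z)=(z-y)\cdot e/|y-z|^2$, which takes both signs on $\partial\Omega$. We obtain a pair with
\[
\nabla s_{a,c}(y)\cdot e=\phi(c)-\phi(a)>0.
\]
Compactness of the set of unit vectors and Taylor's formula give ii). \hfill$\square$

\subsection{Gluing the special solutions}

Suppose that two pairs $(a,c)$ and $(a',c')$ both have their kernels defined at $(x,y)$. We show that the two values agree.

If $a=a'$, both kernels are 2-solutions in the first variable, in the intersection of two hyperbolic half-spaces. This set is connected and contains the part of $\Omega$ near $a$, where both kernels equal $G_1(\cdot,y)$. So they agree. If $c=c'$, the same argument applies in the second variable, by Proposition \ref{kernel} ii).

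In general, with $\phi$ as in \eqref{phi}, we have $\phi(a)<\phi(c)$ and $\phi(a')<\phi(c')$. We may assume that $\phi(a)\le\phi(a')$. Then $\phi(a)<\phi(c')$, so $K_{a,c'}(x,y)$ is defined, and
\[
K_{a,c}(x,y)=K_{a,c'}(x,y)=K_{a',c'}(x,y).
\]

By Lemma \ref{geometry}, for each $y\in\Omega$ the kernels define one matrix $K(\cdot,y)$ whose columns are 2-solutions in all of $\overline\Omega\setminus\{y\}$, and
\begin{equation}\label{growth}
|K(x,y)|\le C|x-y|^{-15/4}\qquad\text{for $x$ near $y$}.
\end{equation}

Fix one pair $(a_0,c_0)$, a connected relatively open set $W_0\subset W_N$ containing $a_0$, and an open ball $U$ with $\overline U\subset W_0\cap\Omega$. The media coincide in $W_0$, and $K(\cdot,y)=G_1(\cdot,y)$ near $a_0$. By unique continuation,
\begin{equation}\label{known}
K(\cdot,y)=G_1(\cdot,y)\ \text{ in }U\qquad(y\in\Omega\setminus\overline U).
\end{equation}

\subsection{A pointwise relation between the fields}

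\begin{lemma}\label{relation}
There is a smooth $6\times6$ matrix function $m$ on $\Omega\setminus\overline U$ such that $R_1F=mR_2F$ there for all $F\in C_0^\infty(U;\C^6)$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{relation}.}
Let $y\in\Omega\setminus\overline U$, and suppose that $R_2F=(E,H)$ vanishes at $y$. Let $p\in\C^6$ and write $K(\cdot,y)p=(E',H')$. By \eqref{dipole}, \eqref{known} and \eqref{green}, for all small $r$,
\begin{equation}\label{flux}
p\cdot(R_1F)(y)=\langle F,K(\cdot,y)p\rangle=-\int_{|x-y|=r}n\cdot(H\times E'+E\times H'),
\end{equation}
where $n=(x-y)/r$. There is no term on $\partial\Omega$, because both electric fields are normal there.

Since $\nabla\times E(y)=i\omega\mu_2(y)H(y)=0$, we have $E=\nabla Q+O(|x-y|^2)$, where $Q$ is a homogeneous quadratic polynomial in $x-y$. Stokes' theorem on the sphere gives
\[
\int_{|x-y|=r}n\cdot(\nabla Q\times H')=-\int_{|x-y|=r}Q\,n\cdot\nabla\times H'=i\omega\int_{|x-y|=r}Q\,\gamma_2\,n\cdot E'.
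\]
By \eqref{growth}, this integral and the contribution of the remainder are both $O(r^{2+2-15/4})=O(r^{1/4})$. The term $H\times E'$ is treated in the same way. Letting $r\to0$ in \eqref{flux}, we find that $(R_1F)(y)=0$.

By Lemma \ref{jets}, the map $F\mapsto(R_2F)(y)$ is onto $\C^6$. Hence there is a unique matrix $m(y)$ with $(R_1F)(y)=m(y)(R_2F)(y)$ for all $F$. Locally, $m$ is obtained by inverting the matrix formed by six linearly independent fields $R_2F$, so it is smooth. \hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{main} i).}
Write $\psi=R_2F=(\psi^1,\psi^2)$ for the electric and magnetic parts, and divide $m$ into $3\times3$ blocks $m_{ik}$. Maxwell's equations for the $j$-th medium are
\[
\nabla\times\psi^i=\sum_k(V_j)_{ik}\psi^k,\qquad V_j=i\omega\begin{pmatrix}0&\mu_j\\-\gamma_j&0\end{pmatrix}.
\]
On $\Omega\setminus\overline U$, the field $\psi$ satisfies them with $j=2$ and $m\psi$ satisfies them with $j=1$.

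First use Lemma \ref{jets} to choose $\psi(y)=0$ and arbitrary symmetric trace-free matrices $\nabla\psi^k(y)$. The curls of both parts of $m\psi$ vanish at $y$. So each block $b=m_{ik}(y)$ has the property that $bX$ is symmetric for every symmetric trace-free $X$. Diagonal matrices $X$ show that $b$ is diagonal, and off-diagonal ones then show that it is scalar. Thus $m_{ik}=\mathsf m_{ik}I_3$ for a $2\times2$ matrix function $\mathsf m$.

The equations for $m\psi$ now become
\[
\sum_k\nabla\mathsf m_{ik}\times\psi^k=\sum_k(V_1\mathsf m-\mathsf mV_2)_{ik}\,\psi^k.
\]
The values $\psi^k(y)$ are arbitrary. On the left they are multiplied by antisymmetric matrices and on the right by scalars. Therefore
\[
\nabla\mathsf m=0,\qquad V_1\mathsf m=\mathsf mV_2.
\]
By Proposition \ref{orth}, $R_1F=R_2F$ in $W_D$. So $\mathsf m$ is the identity on the non-empty set $(W_D\cap\Omega)\setminus\overline U$, and hence on the connected set $\Omega\setminus\overline U$. It follows that $V_1=V_2$ there. The media also coincide on $\overline U\subset W$. \hfill$\square$

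\section{Proof of non-uniqueness}\label{counter}

Suppose that the sets are not linked. There are a unit vector $e$ and a number $h\in(-1,1)$ such that $x\cdot e<h$ on $\overline{\Gamma_N}$ and $x\cdot e>h$ on $\overline{\Gamma_D}$. Take $a=-e$ and $c=e$. On $\partial\Omega$, the function $s$ is an increasing function of $x\cdot e$. So there are $s_0\in\R$ and $\eta>0$ with
\[
\overline{\Gamma_N}\subset O^-:=\Omega^-_{s_0-\eta},\qquad \overline{\Gamma_D}\subset O^+:=\Omega^+_{s_0+\eta}.
\]
The function
\[
\beta=\frac{\sech(s-s_0)}{\varrho}=\frac{4}{e^{-s_0}|x-a|^2+e^{s_0}|x-c|^2}
\]
is smooth and positive on $\overline\Omega$. For $s_0=0$ it is Maxwell's fish-eye profile $2/(1+|x|^2)$.

Choose smooth functions $\hat\varepsilon,\hat\mu>0$ and $\hat\sigma\ge0$ on $\R$, not all even, such that $\hat\varepsilon-1$, $\hat\mu-1$ and $\hat\sigma$ have compact support in $(-\eta,\eta)$. Define
\begin{equation}\label{media}
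\begin{aligned}
(\varepsilon_1,\sigma_1,\mu_1)&=\beta\cdot(\hat\varepsilon,\hat\sigma,\hat\mu)(s-s_0),\\
(\varepsilon_2,\sigma_2,\mu_2)&=\beta\cdot(\hat\varepsilon,\hat\sigma,\hat\mu)(s_0-s).
\end{aligned}
\end{equation}
These media are admissible and different, and they coincide in $O^-\cup O^+$. One may take $\hat\sigma=0$ and $\hat\mu=1$, or $\hat\sigma\ne0$.

\begin{proposition}\label{mirror}
The media \eqref{media} have the same resonant frequencies. At any other frequency, $R_1F=R_2F$ in $O^-$ for every $F\in L^2(O^+;\C^6)$.
\end{proposition}

\noindent\textbf{Proof of Proposition \ref{mirror}.}
We work with the equations \eqref{cyl} on the cylinder. Sources are multiplied by $\varrho$, so that $\langle\cdot,\cdot\rangle$ becomes the bilinear $L^2$ pairing of the cylinder. The coefficients $\gamma_j\varrho$ and $\mu_j\varrho$ depend only on $s$.

Let $\rho$ be the reflection $s\mapsto2s_0-s$, and put $(E,H)^\rho=(\rho^*E,-\rho^*H)$. This involution preserves the pairing and the boundary condition, and $\cL_2\psi^\rho=(\cL_1\psi)^\rho$. So the resonant frequencies agree, and $R_2F=(R_1F^\rho)^\rho$. For $F,F'$ supported in $O^+$ define
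\[
b(F,F')=\langle R_1F,(F')^\rho\rangle.
\]
By the symmetry of $R_1$,
\[
\langle R_2F,(F')^\rho\rangle=\langle R_1F^\rho,F'\rangle=b(F',F).
\]
It therefore suffices to prove that $b$ is symmetric.

Let $Y$ run through real orthonormal bases of Dirichlet and of Neumann eigenfunctions on $S$. Let $\mathcal M_Y$ consist of the fields
\begin{align*}
E&=g_0(s)Y\,ds+g(s)\,dY,&H&=k(s)*_SdY&&\text{(Dirichlet)},\\
E&=g(s)*_SdY,&H&=k_0(s)Y\,ds+k(s)\,dY&&\text{(Neumann)}.
\end{align*}
By the Hodge decomposition on $S$, these spaces give an orthogonal decomposition of the $L^2$ fields on each slice. They are preserved by the reflection. Because $\varrho$ is comparable to $\sech(s-s_0)$, the corresponding projections are bounded on fields and on sources.

The projections commute with multiplication by functions of $s$. They also commute with $*d$ on electric fields of compact support in $\Omega$, hence on $H_0(\mathrm{curl})$, and by transposition on magnetic fields in $H(\mathrm{curl})$. So they commute with $R_1$. Different spaces $\mathcal M_Y$ are thus orthogonal for $b$, and we may assume that $F,F'\in\mathcal M_Y$.

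The 1-solutions in $O^+$ which belong to $\mathcal M_Y$ form a space of dimension at most one. For constant $Y$ there is only the zero solution. Otherwise \eqref{cyl} determines the $ds$ component from $g$ and $k$, and gives a first order linear system for $(g,k)$. For two solutions, the flux of $H\times E'+E\times H'$ through a slice is a non-zero multiple of the determinant of their vectors $(g,k)$. This flux vanishes, by \eqref{green} applied between the slice and the point $c$. So the solutions are proportional. Let $\varphi$ span their space.

The coefficients in $O^-$ are the reflections of those in $O^+$. Hence both $(R_1F)^\rho$ and $R_1(F')^\rho$ are 1-solutions in $O^+$, equal there to $\alpha(F)\varphi$ and $\alpha'(F')\varphi$, say. Then
\[
b(F,F')=\alpha(F)\langle\varphi,F'\rangle=\alpha'(F')\langle\varphi,F\rangle.
\]
So $b(F,F')$ is a constant multiple of $\langle\varphi,F\rangle\langle\varphi,F'\rangle$, which is symmetric. \hfill$\square$

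\medskip
\noindent\textbf{Proof of Theorem \ref{main} ii).}
Given $f$ supported in $\Gamma_D$, choose a smooth field $\psi_0=(E_0,0)$ supported in $O^+$ with $N\times E_0=f$. The source $F=\cL_1\psi_0=\cL_2\psi_0$ is supported in $O^+$, and the solutions with boundary value $f$ are $\psi_0-R_jF$. By Proposition \ref{mirror} they agree in $O^-$, which contains $\Gamma_N$. \hfill$\square$

\section{The Schr\"odinger equation}

\noindent\textbf{Proof of Theorem \ref{scalar}.}
Write the equation as a system for $\psi=(u,P)$, with $P$ a vector field:
\[
\cL\psi=(-\nabla\cdot P+qu,\ \nabla u-P),\qquad \cL\psi\cdot\psi'-\psi\cdot\cL\psi'=\nabla\cdot(uP'-u'P).
\]
With the boundary condition $u=0$, this operator has a symmetric inverse $R$, bounded on $L^2(\Omega;\C^{n+1})$. Its homogeneous solutions are the pairs $(u,\nabla u)$ with $(-\Delta+q)u=0$. On the cylinder $\R\times S$, where $S$ is now a hemisphere of dimension $n-1$, we have $du=P$, $dP=0$ and $|d^*P|\le C|\psi|$ on bounded sets. Both $u$ and $P$ satisfy the relative boundary condition. So \eqref{evol} holds.

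Proposition \ref{orth}, Lemma \ref{three}, Proposition \ref{kernel}, Lemma \ref{geometry} and the gluing argument used only Green's formula, the boundedness and symmetry of $R$, regularity, unique continuation and \eqref{evol}. They remain valid, with the following exponents. The power of $r$ is $-n/2$ in \eqref{interior} and $-(n-1)/2$ in \eqref{point}. The power of $\tau$ in \eqref{coeff} is $n/2$. The slice norm in Step 3 is $O(\delta^{-n/2-5/4})$, and \eqref{growth} becomes
\[
|K(x,y)|\le C|x-y|^{-n-3/4}.
\]

Suppose that the sets are linked, and choose $U$ as in Section 6. Let $u_j$ solve $(-\Delta+q_j)u_j=F\in C_0^\infty(U)$ with zero boundary values, and let $y\in\Omega\setminus\overline U$. Write $K(\cdot,y)p=(k,\nabla k)$. Radial integration gives $k=O(r^{-n+1/4})$, where $r=|x-y|$. If $u_2$ and $\nabla u_2$ vanish at $y$, the analogue of \eqref{flux} is
\[
p\cdot(u_1,\nabla u_1)(y)=-\int_{|x-y|=r}(u_2\,\partial_rk-k\,\partial_ru_2)=O(r^{1/4}).
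\]
So $u_1$ and $\nabla u_1$ vanish at $y$ as well.

The second order jets of $u_2$ at $y$ are constrained only by the equation. Indeed, as in Lemma \ref{jets}, an annihilating distribution has the form $(-\Delta+q_2)w$ with $w$ supported at $y$. Since it has order at most two, $w$ is a multiple of $\delta_y$.

It follows that $u_1=mu_2+X\cdot\nabla u_2$ on $\Omega\setminus\overline U$, with a smooth function $m$ and a smooth vector field $X$ independent of $F$. Choose $u_2$ with zero first order jet at $y$ and arbitrary trace-free Hessian. Then $0=\nabla u_1(y)=\nabla^2u_2(y)X(y)$, so $X=0$. The equation for $u_1=mu_2$ now reads
\[
2\nabla m\cdot\nabla u_2+\big(\Delta m+(q_2-q_1)m\big)u_2=0.
\]
Hence $m$ is constant. It equals $1$ in $W_D\setminus\overline U$, and so $q_1=q_2$.

Suppose instead that the sets are not linked, and take $a,c,s_0,\eta$ as in Section \ref{counter}. Let $V\in C_0^\infty(-\eta/2,\eta/2)$ be non-negative and non-zero, and put
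\[
q_\theta=\varrho^{-2}V(s-s_0-\theta),\qquad|\theta|<\eta/2.
\]
These potentials are smooth and distinct, vanish in $O^-\cup O^+$, and are small when $V$ is small. On the cylinder,
\[
\varrho^{\frac{n+2}2}(-\Delta+q_\theta)\varrho^{-\frac{n-2}2}=-\partial_s^2-\Delta_S+\tfrac{(n-2)^2}4+V(s-s_0-\theta).
\]
Expand in Dirichlet eigenfunctions of $S$. Each mode is governed by an operator $-\partial_s^2+\kappa^2+V(s-s_0-\theta)$ on $\R$ with $\kappa>0$. Let $f_\pm$ be its solutions which equal $e^{\mp\kappa s}$ near $\pm\infty$. For $s<s_0-\eta$ and $s'>s_0+\eta$, its Green function is
\[
\frac{e^{-\kappa(s'-s)}}{f_-'f_+-f_-f_+'}.
\]
Translating the potential by $\theta$ replaces $f_\pm(s)$ by $e^{\mp\kappa\theta}f_\pm(s-\theta)$, which leaves the denominator unchanged. So the solution in $O^-$ produced by a source in $O^+$ does not depend on $\theta$. As in the proof of Theorem \ref{main} ii), neither does $\Lambda_{q_\theta}$. \hfill$\square$

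\end{document}
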